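\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\let\Im\undefined \let\Re\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Law}{Law}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cau}{\mathcal C}

\begin{document}

\title{On the Cauchy distribution in spectral problems\\ without stationarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Aizenman and Warzel showed that stationarity forces the boundary values of a
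Herglotz--Pick function with singular spectrum to follow a Cauchy law. We prove
this law at a fixed energy, with no stationarity assumption, for resolvents of
random Schr\"odinger operators on graphs of polynomial growth. For the Anderson
model on $\Z^d$, with uniform or Gaussian potential for instance, it holds in
every dimension, at every disorder strength and at every energy, with a rate of
convergence. Nothing needs to be known about localization or level statistics.
The proof also shows that the density of states is continuous at every disorder.
For general Herglotz--Pick functions, we strengthen the weak convergence in the
original theorem to a uniform bound on the ratio of densities.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A hermitian $n\times n$ matrix $H$ and a matrix $\varrho\ge0$ determine the function
\begin{equation}\label{eq:R}
R^\varrho(z)=\tr\big[\varrho\,(H-z)^{-1}\big].
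\end{equation}
It is a Herglotz--Pick (HP) function: it is analytic, with nonnegative imaginary
part, in the upper half plane $\C^+$. The basic cases are the normalized trace,
$\varrho=1/n$, and the matrix element in a unit vector,
$\varrho=|u\rangle\langle u|$. We study the law of $R^\varrho(E)$ for random $H$
and real $E$.

For $\Im\Gamma\ge0$ let $\Cau_\Gamma$ be the Cauchy law with barycenter $\Gamma$,
that is, the law of $\Re\Gamma+\xi\Im\Gamma$, where $\xi$ has the density
$1/[\pi(1+\xi^2)]$. The main theorem of Aizenman and Warzel \cite[Thm.~2.3]{AW}
concerns an HP function $F$ whose boundary values are real almost everywhere. It
assumes that $F$ is \emph{shift amenable}, meaning that the law of $F(x+i0)$, with
$x$ uniform in $[-L/2,L/2]$, converges as $L\to\infty$. It concludes that the
limit is $\Cau_\Gamma$, with $\Gamma=\lim_{\eta\to\infty}F(i\eta)$.

This is a statement about averages over $x$. It gives the law at a prescribed
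point when $F$ is random, stationary and ergodic. To use it for \eqref{eq:R} at a
prescribed energy, one therefore first shows that $R^\varrho(E+z/n)$ has a
stationary limit. In \cite{AW} this is done for diagonal matrices, and for Wigner
matrices by means of the local semicircle law and sine kernel universality. For
the Anderson model the local statistics are known under localization \cite{Min}.
They are not known in the bulk of the spectrum at weak disorder on $\Z^d$,
$d\ge3$, where absolutely continuous spectrum was announced only recently
\cite{OAI}.

Our main result, Theorem~\ref{thm:main}, removes both the stationarity assumption
and the average over the energy for random Schr\"odinger operators. It is a finite
volume estimate, valid at each energy and for each spread out $\varrho$. A
companion result, Theorem~\ref{thm:shift}, stays in the deterministic setting of
\cite{AW}. It dispenses with shift amenability and gives a local limit theorem with
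an explicit error.

The closest recent work on the Cauchy law is by Najnudel and Nikeghbali \cite{NN}.
They give a quantitative construction for stationary point measures, and a transfer
theorem which they apply to the zeros of the zeta function. There too the law comes
from stationarity or from a random point of evaluation.

The width of the limiting law for the trace is $\pi$ times the density of states.
A theorem at every energy thus requires control of that density at every point.
Wegner \cite{Weg} proved that it is bounded. Further regularity is known in one
dimension \cite{ST}, at strong disorder \cite{CFS,BCKP,DFS}, in the localized
regime \cite{DKM}, and for Cauchy potentials and laws derived from them
\cite{Llo,Dol,FH}. To our knowledge, its continuity at arbitrary disorder in higher
dimensions, contained in Corollary~\ref{cor:Zd}, is new even for uniform or
Gaussian potentials.

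Several of our tools are classical. The relation between Cauchy randomness and
absorption is due to Lloyd \cite{Llo}. A common shift of the potential in a block
appears in the lower bound on the density of states \cite{Weg,HM}. The decay
estimate is of Combes--Thomas type \cite{CT}. The new step is to use random block
shifts to hide absorbing sites from disorder averages of analytic functions.

\section{Cauchy distribution at a fixed energy}

\subsection{Assumptions and main result}

Let $\Lambda$ be a finite simple graph with adjacency matrix $A$, and let $B(x,r)$
be the closed balls of the graph distance. We consider $H=A+V$, with $V$ a real
random diagonal matrix. For some constants $d\ge1$ and $K\ge2$ we assume:
\begin{enumerate}
\item[(A1)] $\Lambda$ has no isolated vertex, and $|B(x,r)|\le Kr^d$ for all $x$
and all $r\ge1$.
\item[(A2)] The $V_x$ are independent and have densities $p_x$ of bounded
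variation, with $\int(1+|v|)^3\,|dp_x(v)|\le K$.
\end{enumerate}
The $V_x$ need not be identically distributed. Every nondegenerate uniform,
Gaussian or exponential law satisfies (A2) for some $K$. The spectral parameter
ranges over
\[
D=\{z:\ |\Re z|\le K,\ 0<\Im z\le1\}.
\]
Since $K$ may be increased, no energy is excluded.

Constants $c,C>0$ depend only on $d$ and $K$, and may change from line to line.
With the same convention we write
\begin{equation}
\eps(r)=C\exp\big(-c\,|\log r|^{1/d}\big),\qquad 0<r\le1 .
\end{equation}
For fixed $a>0$, each of $r^a$, $\eps(r^a)$, $\eps(r)^a$ and
$\int_0^r\eps(u)\,du/u$ is again bounded by a function of this form. The distance
$d_{BL}$ between two laws is the largest difference of their integrals over
$1$-Lipschitz functions bounded by $1$.

\begin{theorem}\label{thm:main}
Assume {\rm(A1)} and {\rm(A2)}, and let $\varrho\ge0$ be deterministic with
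$\tr\varrho=1$.
\begin{enumerate}
\item The function $\Gamma(z)=\E R^\varrho(z)$ extends continuously from $D$ to
$\overline D$. There $|\Gamma|\le C$, and
$|\Gamma(z)-\Gamma(z')|\le\eps(|z-z'|)$ for $0<|z-z'|\le1$.
\item For every $E\in[-K,K]$,
\begin{equation}\label{eq:main}
d_{BL}\big(\Law R^\varrho(E),\ \Cau_{\Gamma(E)}\big)\ \le\
\eps\Big(\sum_x\varrho_{xx}^2\Big).
\end{equation}
\end{enumerate}
\end{theorem}

The error is $\eps(1/|\Lambda|)$ for the normalized trace, and $\eps(\|u\|_4^4)$
for the matrix element in a unit vector $u$.

We deduce the theorem from two statements. For a stationary HP function $F$ and
bounded analytic $\Psi$, the mean $\E\Psi(F(z))$ does not depend on $z$ \cite{AW}.
The first statement is a substitute for this identity. Its proof occupies
Sections~\ref{sec:complex}--\ref{sec:proof}.

\begin{proposition}\label{prop:stab}
Assume {\rm(A1)} and {\rm(A2)}. For all deterministic $\varrho\ge0$, all $b\in\R$,
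and all $z,z'\in D$ with $0<|z-z'|\le1$,
\begin{equation}\label{eq:stab}
\Big|\,\E\frac1{R^\varrho(z)+b+i}-\E\frac1{R^\varrho(z')+b+i}\,\Big|
\le(1+\tr\varrho)\,\eps(|z-z'|).
\end{equation}
\end{proposition}

The second is a routine concentration bound.

\begin{lemma}\label{lem:var}
For $z\in D$ and $\eta=\Im z$,
\[
\E|R^\varrho(z)-\E R^\varrho(z)|^2\le C\eta^{-4d-4}\sum_x\varrho_{xx}^2 .
\]
\end{lemma}

\begin{proof}
For every real potential, the Combes--Thomas bound \cite[Ch.~10]{AWbook} gives
\[
|(H-z)^{-1}_{xy}|\le k_{xy}:=2\eta^{-1}e^{-c\eta\dist(x,y)} .
\]
By (A1) the symmetric kernel $k$ has row sums at most $C\eta^{-d-1}$, which also
bounds its norm on $\ell^4$. Replace $V_x$ by an independent copy $V_x'$. By the
resolvent identity and $|\varrho_{yy'}|^2\le\varrho_{yy}\varrho_{y'y'}$, this
changes $R^\varrho(z)$ by at most
$|V_x-V_x'|\,(\sum_yk_{xy}\varrho_{yy}^{1/2})^2$. The Efron--Stein inequality
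\cite{Ste} bounds the variance by half the sum over $x$ of the mean squares of
these changes. Finally, $\E V_x^2\le C$ by (A2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
1. The disjoint union of $n$ independent copies of $(\Lambda,V)$ satisfies (A1)
and (A2) with the same constants. Apply \eqref{eq:stab} to it, with $b=0$ and the
matrix $\frac tn(\varrho\oplus\dots\oplus\varrho)$, where $0<t\le1$. As
$n\to\infty$, the law of large numbers gives
\begin{equation}\label{eq:copies}
\Big|\frac1{t\Gamma(z)+i}-\frac1{t\Gamma(z')+i}\Big|\le2\eps(|z-z'|).
\end{equation}
Choose $\eta_0\in(0,1]$ so that the right side is at most $1/4$ when
$|z-z'|\le\eta_0$. If $\Im z\ge\eta_0$, then $|\Gamma(z)|\le1/\eta_0$. If
$\Im z<\eta_0$, take $t=\eta_0$ and $z'=\Re z+i\eta_0$. The second fraction then
has modulus at least $1/2$, so the first has modulus at least $1/4$. Thus
$|\Gamma|\le5/\eta_0$ on $D$. Now \eqref{eq:copies} with $t=1$ gives the modulus
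of continuity, and with it the extension.

2. Write $R=R^\varrho$, $\sigma=\sum_x\varrho_{xx}^2$ and
$\eta=\sigma^{1/(8d+8)}$. Almost surely $E$ is not an eigenvalue, because
$\det(H-E)$ is a nonzero polynomial in $V$. By bounded convergence,
\eqref{eq:stab} therefore holds with $z=E$ and $z'=E+i\eta$. We use it for
$\varrho/y$ and $b/y$, where $0<y\le1$. Lemma~\ref{lem:var} and part~1 give
$\E|R(E+i\eta)-\Gamma(E)|\le\eps(\sigma)$. Together these bounds yield
\[
\sup_{b\in\R}\Big|\,\E\frac1{R(E)+b+iy}-\frac1{\Gamma(E)+b+iy}\,\Big|
\le\frac\delta{y^2},\qquad\delta=\eps(\sigma).
\]
Take imaginary parts. With $\xi$ an independent standard Cauchy variable, the
densities of $R(E)+y\xi$ and of $\Cau_{\Gamma(E)+iy}$ differ by at most
$\delta/y^2$. The latter law has mass at most $C/T$ outside $[-T,T]$, so the total
variation distance is at most $C(T\delta/y^2+1/T)$. Adding $y\xi$ changes a law by
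at most $\E\min(y|\xi|,2)\le C\sqrt y$ in $d_{BL}$. We may assume $\delta\le1$.
The choice $y=1/T=\delta^{1/4}$ bounds the left side of \eqref{eq:main} by
$C\delta^{1/8}$.
\end{proof}

\subsection{The Anderson model, and the relation with averages over shifts}

Condition (A1) holds for discrete tori and for all finite subgraphs of $\Z^d$
without isolated vertices. For cubes the barycenter can be identified as follows.

\begin{corollary}\label{cor:Zd}
Let $H=A+V$ on $\ell^2(\Z^d)$, with i.i.d.\ $V_x$ satisfying {\rm(A2)}. Let $H_L$
be its restriction to $\Lambda_L=\{1,\dots,L\}^d$, $L\ge2$.
\begin{enumerate}
\item The function $\Gamma_\infty(z)=\E\langle\delta_0,(H-z)^{-1}\delta_0\rangle$
extends continuously to $\C^+\cup\R$, with modulus of continuity $\eps$ on
$\overline D$. In particular the density of states measure has the continuous
density $\pi^{-1}\Im\Gamma_\infty(E)$.
\item For every $E\in\R$, the variable $L^{-d}\tr(H_L-E)^{-1}$ converges in law to
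$\Cau_{\Gamma_\infty(E)}$. For $|E|\le K$ the distance $d_{BL}$ to the limit is at
most $C\exp(-c(\log L)^{1/d})$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume $K\ge3^d$, so that (A1) holds. Put
$\Gamma_L(z)=L^{-d}\,\E\tr(H_L-z)^{-1}$. Cutting the edges which leave $\Lambda_L$
is a perturbation of trace norm at most $CL^{d-1}$. The resolvent identity and
translation invariance give
\[
|\Gamma_L(z)-\Gamma_\infty(z)|\le CL^{-1}(\Im z)^{-2}.
\]
Hence $\Gamma_\infty$ inherits the bounds in part~1 of Theorem~\ref{thm:main}, and
Stieltjes inversion gives the density. Comparison at $E+iL^{-1/4}$ shows that
$|\Gamma_L(E)-\Gamma_\infty(E)|\le\eps(1/L)$. Since
$d_{BL}(\Cau_\Gamma,\Cau_{\Gamma'})\le C|\Gamma-\Gamma'|^{1/2}$, the second claim
follows from \eqref{eq:main}.
\end{proof}

For a single deterministic HP function the point of evaluation has to be sampled,
as in \cite{AW}. In that setting we prove the following in
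Appendix~\ref{app:shift}.

\begin{theorem}\label{thm:shift}
Let $F$ be an HP function whose boundary values are real almost everywhere on an
interval $I$ of length $L$. Let $\nu$ be the law of $F(x+i0)$ for $x$ uniform in
$I$. Let $\gamma$ consist of the three sides in $\C^+$ of the square with base $I$.
For $\Gamma\in\C^+$ put
\[
\delta=\frac1L\int_\gamma\Big|\frac{F(z)-\Gamma}{F(z)-\overline\Gamma}\Big|\,|dz| .
\]
If $\delta<1/9$, then $\nu$ is absolutely continuous and
$\|d\nu/d\Cau_\Gamma-1\|_\infty\le150\,\delta$.
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item Suppose $F$ is real almost everywhere on $\R$ and
$F(i\eta)\to\Gamma\in\C^+$. By Vitali's theorem and bounded convergence,
$\delta\to0$ for $I=[-L/2,L/2]$. Shift amenability implies that $\lim F(i\eta)$
exists \cite[Lemma~2.5]{AW}. Thus Theorem~\ref{thm:shift} contains
\cite[Thm.~2.3]{AW} whenever the limit law is not a point mass. Weak convergence
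alone could also be read off from Pearson's theory of value distribution, see
\cite[Sec.~2]{Rem}. The addition here is the bound on the ratio of densities, which
is uniform even in the tails.
\item Isolated vertices must be excluded in Theorem~\ref{thm:main}. If $A=0$ and
the $V_x$ are uniform on $[0,1]$, the normalized trace at $E=0$ tends to $+\infty$.
\item We do not claim that the rate in \eqref{eq:main} is optimal. The theorem
makes no assertion about convergence of the eigenvalue process.
\end{enumerate}

\section{Resolvents with absorbing potentials}\label{sec:complex}

This section is deterministic. We write $\Lambda$ for a graph satisfying (A1), and
fix $b\in\R$ and $\varrho\ge0$. An \emph{absorbing potential} is a vector
$q\in\C^\Lambda$ with $a_x:=-\Im q_x>0$ for all $x$.

The matrix $G(q)=(A+q)^{-1}$ is symmetric. Replacing $\varrho$ by
$(\varrho+\varrho^T)/2$ therefore changes neither $\tr\varrho G(q)$ nor the
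diagonal of $\varrho$, and we may assume that $\varrho$ is real. Put
\[
\phi=\varrho^{1/2},\qquad \Phi(q)=\frac1{\tr\varrho G(q)+b+i},\qquad
\psi(q)=\Phi(q)\,G(q)\phi .
\]
The function $\Phi$ is analytic and $|\Phi|\le1$. We denote the rows of the
matrices $\phi$ and $\psi$ by $\phi_x$ and $\psi_x$, their Euclidean norm by
$|\cdot|$, and their bilinear product by a dot. Thus $|\phi_x|^2=\varrho_{xx}$ and
\begin{equation}\label{eq:wave}
(A+q)\psi=\Phi\,\phi .
\end{equation}
The Hilbert--Schmidt product $\langle\cdot,\cdot\rangle$ is antilinear in its first
argument.

\subsection{Comparison of two potentials}

\begin{lemma}\label{lem:id}
Let $q,q'$ be absorbing potentials, and $a=-\Im q$. Then
\begin{gather}
\sum_xa_x|\psi_x(q)|^2\le1,\label{eq:ward}\\
\Phi(q)-\Phi(q')=\sum_x(q_x-q_x')\,\psi_x(q)\cdot\psi_x(q'),\label{eq:res}\\
\sum_xa_x|\psi_x(q)-\psi_x(q')|^2\le
\sum_x\frac{|q_x-q_x'|^2}{a_x}\,|\psi_x(q')|^2.\label{eq:comp}
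\end{gather}
In particular, $\partial_x\Phi:=\partial\Phi/\partial q_x$ satisfies
$|\partial_x\Phi|\le|\psi_x|^2$.
\end{lemma}

\begin{proof}
Since $\Im G=G^*aG$, the sum in \eqref{eq:ward} equals
$|\Phi|^2\Im\tr\varrho G\le1$. Equation \eqref{eq:res} follows from the resolvent
identity and the symmetry of $G$.

For \eqref{eq:comp} put $u=\psi(q)-\psi(q')$ and $\beta=\Phi(q)-\Phi(q')$. By
\eqref{eq:wave} and $\langle\phi,\psi\rangle=1-(b+i)\Phi$,
\[
(A+q)u=\beta\phi-(q-q')\psi(q'),\qquad\langle\phi,u\rangle=-(b+i)\beta .
\]
Pair the first equation with $u$ and take imaginary parts. This gives
\[
\sum_xa_x|u_x|^2+|\beta|^2=\Im\langle u,(q-q')\psi(q')\rangle ,
\]
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

For $N\subset\Lambda$ let $q^N$ equal $-i$ on $N$ and $q$ elsewhere. We say that an
\emph{absorber} has been placed on $N$. Define
\[
I_N(q)=\sum_{x\in N}|\psi_x(q^N)|^2,\qquad
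\varrho(N)=\sum_{x\in N}\varrho_{xx},\qquad
\theta(w)=\frac{(1+|w|)^2}{|\Im w|}.
\]
Note that $I_N(q)$ does not depend on the values of $q$ on $N$.

\begin{lemma}\label{lem:abs}
For every absorbing potential $q$ and every nonempty $N\subset\Lambda$,
\begin{align}
\sum_{x\in N}a_x|\psi_x(q)|^2&\le4\sum_{x\in N}\theta(q_x)\,|\psi_x(q^N)|^2,
\label{eq:a}\\
|\Phi(q)-\Phi(q^N)|&\le2\sum_{x\in N}\theta(q_x)\,|\psi_x(q^N)|^2,\label{eq:b}\\
I_N(q)&\le\big(2+\max_{x\in N}|q_x|\big)^2\sum_{x\in N}|\psi_x(q)|^2.\label{eq:c}
\end{align}
\end{lemma}

\begin{proof}
Both $a_x$ and $|q_x+i|^2/a_x$ are at most $\theta(q_x)$. So \eqref{eq:a} follows
from \eqref{eq:comp} with $q'=q^N$ and the triangle inequality. Then \eqref{eq:b}
follows from \eqref{eq:res}, the Cauchy--Schwarz inequality and \eqref{eq:a}. For
\eqref{eq:c}, use \eqref{eq:comp} with the roles of $q$ and $q^N$ exchanged.
\end{proof}

\subsection{Decay across an absorbing region}

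\begin{lemma}\label{lem:CT}
Let $N\subset B\subset\Lambda$ and $f:\Lambda\to[0,T]$. Suppose that $f=T$ on $N$,
that $f=0$ on $\Lambda\setminus B$ and at all its neighbors, and that
\[
|f(x)-f(x')|\le\frac1{4K}\min(a_x,a_{x'},1)\qquad\text{for every edge }\{x,x'\}.
\]
Then $\psi=\psi(q)$ satisfies
\[
\sum_{x\in N}a_x|\psi_x|^2\le2e^{-T}\sum_{x\in B}a_x|\psi_x|^2
+2\sum_{x\in B}\frac{\varrho_{xx}}{a_x}.
\]
\end{lemma}

\begin{proof}
Put $\chi=e^f-1$ and $\Sigma=\sum_{x\in B}a_xe^{f(x)}|\psi_x|^2$. Pairing
\eqref{eq:wave} with $\chi\psi$ and taking imaginary parts, we get
\[
\Sigma-\sum_{x\in B}a_x|\psi_x|^2\le
\sum_{\{x,x'\}}|\chi(x)-\chi(x')|\,|\psi_x||\psi_{x'}|
+\sum_{x\in B}e^{f(x)}|\psi_x||\phi_x| .
\]
Only edges with both ends in $B$ contribute, and for these
\[
|\chi(x)-\chi(x')|\le(2K)^{-1}\min\big(a_xe^{f(x)},a_{x'}e^{f(x')}\big).
\]
Degrees are at most $K$, so the sum over edges is at most $\Sigma/4$. The last sum
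is at most $\Sigma/4+e^T\sum_{x\in B}\varrho_{xx}/a_x$. Solve for $\Sigma$ and use
$\Sigma\ge e^T\sum_{x\in N}a_x|\psi_x|^2$.
\end{proof}

\section{Screening of an absorber by the disorder}\label{sec:screen}

The plan for Proposition~\ref{prop:stab} is as follows. The derivative of
$\E\Phi(V-z)$ is at most $1/\eta$, where $\eta=\Im z$. This just fails to be
integrable. If absorbers are inserted with a density $s\gg\eta$, the bound improves
to about $1/s$. We insert them only at the centers of balls in which the potential
carries a common random shift. A wave which travels to the center and back then
acquires a random phase. As a result, the absorbers have almost no effect on the
mean of $\Phi$.

\subsection{A deformation of the single site law}

\begin{lemma}\label{lem:site}
The potential can be realized as part of independent triples $(V_x,h_x,J_x)$, with
$0<h_x\le1$ and $|J_x|\le2$, so that the following hold.
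\begin{enumerate}
\item For $t\in[-1,1]$, the law of $V_x+th_x$ has a density with respect to that of
$V_x$, with values between $(1+|t|/2)^{-1}$ and $2$.
\item $\E\Psi(V_x)=\E[J_x\Psi(V_x-ih_x)]$ whenever $\Psi$ is bounded on the closed
lower half plane and analytic in a neighborhood of it.
\item $\E[(1+V_x^2)/(r+h_x)]\le C\log(2/r)$ for $0<r\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $x$ and first write $p$ as a mixture of uniform laws. Let $p_\pm$
be the distribution functions of the positive and negative parts of the measure
$dp$. These parts have the same mass $m_0$, and $p=p_+-p_-\ge0$. For $0<u<m_0$ put
\[
\alpha(u)=\min\{v:p_+(v)\ge u\},\qquad\beta(u)=\min\{v:p_-(v)\ge u\}.
\]
Then $\alpha\le\beta$ and $p=\int_0^{m_0}1_{[\alpha(u),\beta(u))}\,du$. Under
$\alpha$ and $\beta$, the measure $du$ is mapped to the two parts of $dp$. Cut each
nonempty interval $[\alpha,\beta)$ into $\lceil\beta-\alpha\rceil$ equal pieces, and
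select a piece with weight $du$ times its length. Let $X$ be its midpoint and
$\lambda\le1/2$ its half length. Then $V=X+\lambda U$ has density $p$, where $U$ is
uniform on $(-1,1)$ and independent of $(X,\lambda)$. By (A2),
\begin{equation}\label{eq:mix}
\E\frac{1+X^2}\lambda\le2\int_0^{m_0}(1+|\alpha|+|\beta|)^3\,du\le C .
\end{equation}

Put $h=\lambda(1-U^2)/4$ and $J=1+iU/2$. For $t\in[-1,1]$ the map
$v\mapsto v+t(1-v^2)/4$ is a diffeomorphism of $[-1,1]$. Its derivative lies between
$1/2$ and $1+|t|/2$, which gives~1. For $t=-i$ the same map parametrizes a contour
from $-1$ to $1$ in the lower half plane, and Cauchy's theorem gives~2. Statement~3
follows from \eqref{eq:mix} and $r+h\ge\lambda\,(r+(1-U^2)/4)$.
\end{proof}

By statement~3, $\Pb(h_x<r)\le Cr\log(2/r)$. We fix $r_0\in(0,1]$, depending only on
$K$, such that
\begin{equation}\label{eq:bad}
\Pb(h_x<r_0)\le(2eK)^{-4}\quad\text{for all }x,
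\end{equation}
and set $\kappa=r_0/(4K)$.

\subsection{Cells}

Fix $z\in D$, and put
\[
\eta=\Im z,\qquad\ell=\Big\lfloor\frac{|\log\eta|^{1/d}}{K+4}\Big\rfloor,\qquad
m=\lfloor\kappa\ell/12\rfloor .
\]
We assume $\eta$ so small that $m\ge1$, and hence $\ell\ge12$. This choice ensures
\begin{equation}\label{eq:scale}
\eta\;2^{K\ell^d+1}(3e)^m\le1 .
\end{equation}
We write $X\lesssim Y$ for $X\le\ell^CY$. In particular $\log(2/\eta)\lesssim1$, so
the independent variables $\Theta_x=(1+V_x^2)/(\eta+h_x)$ satisfy
$\E\Theta_x\lesssim1$.

The \emph{cell} of a vertex $j$ is $B=B(j,\ell)$. It consists of the \emph{core}
$N=B(j,2)$ and the \emph{shell} $B\setminus N$, which may be empty. For the rest of
this section the potential outside $B$ is absorbing, arbitrary and fixed. Let
$\zeta\in\C$ with $|\zeta|\le\eta/2$. Inside $B$ define
\[
q_x(t)=\begin{cases}
V_x-z-\zeta\,1_{x=j},&x\in N,\\
V_x+th_x-z,&x\in B\setminus N.
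\end{cases}
\]
For $t\in[-1,1]$ let $P^t$ be the law of $(q_x(t))_{x\in B}$. Let $\varphi$ be the
multiple of $(1-t^2)^{m+1}$ with $\int_{-1}^1\varphi=1$. Put
\[
P=P^0,\qquad Q=\int_{-1}^1\varphi(t)\,P^t\,dt ,
\]
and let $Q^\circ$ be the image of $Q$ under $q\mapsto q^N$. As $\varphi$ is even and
decreasing in $|t|$, it gives mass at least $1/|B|$ to $\{|t|\le1/|B|\}$. Statement~1
of Lemma~\ref{lem:site} therefore implies
\begin{equation}\label{eq:PQ}
\frac1{2|B|}\,P\ \le\ Q\ \le\ 2^{|B|}P .
\end{equation}

We write $\E_N$ for the average over the triples in the core. Given $q$ with the
above random values on $N$, let $\hat q_x=q_x-ih_x$ on $N$ and $\hat q=q$ elsewhere.
Applying statement~2 of Lemma~\ref{lem:site} at each of the at most $2^dK$ core
vertices, we obtain
\begin{equation}\label{eq:deform}
|\E_N\Psi(q)|\le C\,\E_N|\Psi(\hat q)|,\qquad\text{where }\
\theta(\hat q_x)\le C\Theta_x\ \text{ for }x\in N .
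\end{equation}
We use this for $\Psi(q)=\partial_j\Phi(q)$ and for $\Psi(q)=\Phi(q^N)-\Phi(q)$. Both
are analytic, and they are bounded by $2/\eta$ when the $V_x$, $x\in N$, lie in the
closed lower half plane.

\subsection{Two local estimates}

The first estimate bounds the averaged influence of $q_j$ by the intensity which an
absorber on the core would receive.

\begin{lemma}\label{lem:der}
For every fixed absorbing potential outside $N$,
\[
|\E_N\,\partial_j\Phi(q)|\lesssim I_N(q)+\varrho(N).
\]
\end{lemma}

\begin{proof}
Write $\psi=\psi(\hat q)$, $\theta_x=\theta(\hat q_x)$ and
$\theta'=\sum_{x\in N\setminus\{j\}}\theta_x$. By \eqref{eq:deform} it suffices to
bound $\E_N|\psi_j|^2$. From \eqref{eq:a},
\begin{equation}\label{eq:core}
(1+|\hat q_x|)^2|\psi_x|^2\le4\,\theta_x(\theta_j+\theta')\,I_N,\qquad x\in N .
\end{equation}
By (A1), $j$ has a neighbor $k$. Equation \eqref{eq:wave} at $k$ reads
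\[
\psi_j=\Phi\phi_k-\hat q_k\psi_k-\sum_{x\sim k,\ x\ne j}\psi_x ,
\]
and all the vertices on the right lie in $N\setminus\{j\}$. We may apply
\eqref{eq:core} either at $j$ or at these vertices. Hence
\[
|\psi_j|^2\le C\varrho_{kk}+C\min(\theta_j,\theta')\,(\theta_j+\theta')\,I_N
\le C\varrho_{kk}+2C\,\theta_j\theta'\,I_N .
\]
The variables $\theta_j$ and $\theta'$ are independent and have means $\lesssim1$,
and $I_N$ does not depend on the core.
\end{proof}

The second estimate says that under $Q$ an absorber on the core is nearly invisible.
Note that $I_B$ depends only on the fixed potential outside $B$.

\begin{lemma}[Screening]\label{lem:screen}
For every fixed absorbing potential outside $B$,
\[
\Big|\int\Phi\,d(Q^\circ-Q)\Big|\lesssim e^{-m}I_B+3^m\varrho(B).
\]
\end{lemma}

\begin{proof}
The integral equals $\int_{-1}^1\varphi(t)\Delta(t)\,dt$, where
\[
\Delta(t)=\E\big[\Phi(q(t)^N)-\Phi(q(t))\big]
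\]
is analytic and bounded for $\Im t<\eta$. We claim that for $|t|\le1$ and
$y:=-\Im t>0$,
\begin{equation}\label{eq:Delta}
|\Delta(t)|\lesssim y^{-1}\big[e^{-3my}I_B+\varrho(B)\big].
\end{equation}

\emph{1. The shell absorbs.} Call a shell vertex \emph{bad} if $h_x<r_0$. Call an
edge \emph{good} if both its ends lie in the shell and neither is bad. Let $\tau(x)$
be the least number of good edges on a path from $N$ to $x$, and $\tau(x)=\infty$ if
there is no such path. Put
\[
M=\min\big(\ell,\ \inf\{\tau(x):\dist(x,j)\ge\ell\}\big).
\]
Suppose $M<\ell/4$. Then some self-avoiding path in the shell leads from distance $3$
to distance $\ell$ from $j$ and has fewer than $\ell/4$ good edges. It has
$n\ge\ell-2$ vertices. At least $n-1-\ell/4\ge n/2$ of its edges are not good, so at
least $n/4$ of its vertices are bad. By \eqref{eq:bad} and a union bound,
\[
\Pb(M<\ell/4)\le C\sum_{n\ge\ell-2}K^n\,2^n\,(2eK)^{-n}\le Ce^{-\ell}.
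\]
Hence $\E e^{-\kappa yM}\le Ce^{-\kappa y\ell/4}\le Ce^{-3my}$.

For $x$ in the shell, let $M_x$ be the value of $M$ when $x$ is declared bad. It is
independent of $\Theta_x$. Moreover $M-2\le M_x\le M$, because a self-avoiding path
has at most two edges at $x$. Therefore
\begin{equation}\label{eq:fpp}
\E\big[\Theta_xe^{-\kappa yM}\big]\le\E\Theta_x\;\E e^{-\kappa yM_x}
\lesssim e^{-3my}.
\end{equation}

\emph{2. Proof of \eqref{eq:Delta}.} Average first over the core. By
\eqref{eq:deform} and \eqref{eq:b},
\[
|\Delta(t)|\lesssim\E\,I_N(q(t)).
\]
Consider the potential $q'=q(t)^N$. Its absorption $a'_x$ equals $1$ on the core and
$\eta+yh_x$ on the shell. The function $f(x)=\kappa y\max(M-\tau(x),0)$ equals
$T=\kappa yM$ on $N$, and vanishes at distance $\ge\ell$ from $j$. It changes only
across good edges, and there by at most $\kappa y=r_0y/(4K)$. So Lemma~\ref{lem:CT}
applies to $q'$. Combine it with \eqref{eq:a} for $q'$ and the set $B$, and with
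$1/a_x'\le\theta(q_x')$. This gives
\[
I_N(q(t))\le\sum_{x\in B}\theta(q_x')
\Big[8e^{-\kappa yM}|\psi_x(q^B)|^2+2\varrho_{xx}\Big].
\]
Here $q^B$ is not random. Also $\theta(q'_x)=4$ on the core, and
$\theta(q'_x)\le C\Theta_x/y$ on the shell. Taking expectations and using step~1, we
obtain \eqref{eq:Delta}.

\emph{3. The contour shift.} Replace $[-1,1]$ by the two segments $t=\pm(1-y)-iy$,
$0\le y\le1$. On them $|t|\le1$ and $|1-t^2|\le3y$. Since
$\int_{-1}^1(1-t^2)^{m+1}dt\ge2/(m+2)$, it follows that
$|\varphi(t)|\le(m+2)(3y)^{m+1}$ there. By \eqref{eq:Delta},
\[
\Big|\int_{-1}^1\varphi\,\Delta\,dt\Big|\lesssim
\sup_{0\le y\le1}\,(3y)^m\big[e^{-3my}I_B+\varrho(B)\big].
\]
The lemma follows, since $3y\,e^{-3y}\le e^{-1}$.
\end{proof}

\section{Stability of disorder averages up to the real axis}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
We show that for $z\in D$ and $\eta=\Im z$,
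\begin{equation}\label{eq:goal}
\Big|\frac d{dz}\,\E\Phi(V-z)\Big|\le(1+\tr\varrho)\,\frac{\eps(\eta)}\eta .
\end{equation}
By Cauchy's estimate the left side is at most $1/\eta$. We may thus assume $\eta$
small, and use the notation of Section~\ref{sec:screen}.

\emph{1. Disjoint cells.} By (A1) and greedy coloring, $\Lambda$ splits into at most
$K(2\ell)^d$ classes, each consisting of vertices at mutual distances greater than
$2\ell$. The derivative in \eqref{eq:goal} is the sum over the classes $S$ of the
derivatives at $\zeta=0$ of $\E\Phi(V-z-\zeta1_S)$. Fix one class $S$. Its cells
$B_j$, $j\in S$, are disjoint. We attach the index $j$ to their cores and laws.

\emph{2. Insertion of absorbers.} Put $s_*=\eta e^{m/2}$, and for $0\le s\le s_*$
define
\[
\mu_j=(P_j-sQ_j)+sQ_j^\circ .
\]
By \eqref{eq:scale} and \eqref{eq:PQ}, $\mu_j$ is a probability measure, and
\begin{equation}\label{eq:mu}
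\mu_j\ge\tfrac12P_j+sQ_j^\circ .
\end{equation}
Let $\E_s$ be the expectation for the product law under which $q$ has law $\mu_j$ on
$B_j$, and $q_x=V_x-z$ outside the cells. Set $g(s,\zeta)=\E_s\Phi(q)$. Then
$g(0,\zeta)=\E\Phi(V-z-\zeta1_S)$. The parameter $\zeta$ only translates the
coordinate $q_j$ in $P_j-sQ_j$, and does not enter $Q_j^\circ$. Hence $g$ is a
polynomial in $s$, and is analytic in a neighborhood of $|\zeta|\le\eta/2$.

\emph{3. The absorbers hardly change $g$.} Differentiating the product measure and
applying Lemma~\ref{lem:screen} in each cell, we find
\[
|\partial_sg(s,\zeta)|\lesssim e^{-m}\sum_{j\in S}\E_sI_{B_j}+3^m\tr\varrho .
\]
By Markov's inequality, the event $\max_{B_j}|q_x|^2\le C|B_j|$ has $P_j$-probability
at least $1/2$. By \eqref{eq:mu} its $\mu_j$-probability is at least $1/4$. We
integrate \eqref{eq:c}, for the set $B_j$, over this event. Since $I_{B_j}$ does not
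depend on the potential in $B_j$, the result is
\[
I_{B_j}\lesssim\int\sum_{x\in B_j}|\psi_x(q)|^2\,d\mu_j .
\]
All $a_x$ are at least $\eta/2$, so \eqref{eq:ward} yields
$\sum_j\E_sI_{B_j}\lesssim1/\eta$. Consequently
\begin{equation}\label{eq:cost}
\sup_{|\zeta|\le\eta/2}|g(s_*,\zeta)-g(0,\zeta)|\lesssim
s_*\big(e^{-m}/\eta+3^m\tr\varrho\big).
\end{equation}

\emph{4. With absorbers, $g$ varies slowly in $\zeta$.} Let $s=s_*$. We have
\[
\partial_\zeta g(s,0)=-\sum_{j\in S}\E_s\int\partial_j\Phi\;d(P_j-sQ_j),
\]
where the inner integral is over the potential in $B_j$. The measure $P_j-sQ_j$ lies
between $0$ and $P_j$. It is the product of the original law on the core with a
measure on the shell. Lemma~\ref{lem:der} therefore gives
\[
|\partial_\zeta g(s,0)|\lesssim\sum_{j\in S}\E_s\int I_{N_j}\,dP_j+\tr\varrho .
\]
By \eqref{eq:PQ}, the definition of $Q_j^\circ$, and \eqref{eq:mu},
\[
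\int I_{N_j}\,dP_j\lesssim\int I_{N_j}\,dQ_j
=\int\sum_{x\in N_j}a_x|\psi_x|^2\,dQ_j^\circ
\le\frac1s\int\sum_{x\in N_j}a_x|\psi_x|^2\,d\mu_j .
\]
Summing over $j$ and using \eqref{eq:ward} once more, we get
\begin{equation}\label{eq:slow}
|\partial_\zeta g(s_*,0)|\lesssim1/s_*+\tr\varrho .
\end{equation}

\emph{5. Conclusion.} Apply Cauchy's estimate to $g(s_*,\cdot)-g(0,\cdot)$ on the disc
$|\zeta|\le\eta/2$. By \eqref{eq:cost}, \eqref{eq:slow} and \eqref{eq:scale},
\[
|\partial_\zeta g(0,0)|\lesssim
\frac1{s_*}+\tr\varrho+\frac{s_*}\eta\Big(\frac{e^{-m}}\eta+3^m\tr\varrho\Big)
\lesssim(1+\tr\varrho)\,\frac{e^{-m/2}}\eta .
\]
The number of classes is $\lesssim1$, and $\ell^Ce^{-m/2}\le\eps(\eta)$. This proves
\eqref{eq:goal}.

Finally let $z,z'\in D$ with $r=|z-z'|\le1$. Move each of the two points vertically
up to height $\sqrt r$, if it lies below that height. By \eqref{eq:goal}, each move
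changes $\E\Phi$ by at most $(1+\tr\varrho)\int_0^{\sqrt r}\eps(u)\,du/u$. The new
points are within distance $r$ of each other, and on the segment between them the
derivative is at most $r^{-1/2}$. This gives \eqref{eq:stab}.
\end{proof}

\appendix

\section{A local Cauchy law under shifts}\label{app:shift}

The proof applies a Tauberian contour estimate of Pleijel's type \cite{Ple} to the
functions which define the Aleksandrov--Clark measures \cite{CMR}.

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Put $W=(F-\Gamma)/(F-\overline\Gamma)$. Its boundary values have modulus one almost
everywhere on $I$, and $\delta<1/9$. So $W$ is not constant, $|W|<1$ in $\C^+$, and
$\delta>0$.

Suppose that $|W(z_0)|\ge1/2$ at a point $z_0\in\gamma$. By the Schwarz--Pick lemma,
$|W(z)|\ge1/3$ whenever $|z-z_0|\le|z-\overline{z_0}|/5$. This covers a horizontal or
downward segment of $\gamma$ of length $\Im z_0/3$ starting at $z_0$. Hence
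$\Im z_0\le y_0:=9\delta L<L$. By continuity, $|W|\le1/2$ on
$\gamma_0=\gamma\cap\{\Im z\ge y_0\}$.

For $|w|=1$ the function $k_w=(w+W)/(w-W)$ has positive real part. On $\gamma_0$ it
satisfies $|k_w-1|\le4|W|$ and $|k_w|\le3$. For $0<y<y_0$ define
\[
f_y(w)=\frac1L\int_I\Re k_w(x+iy)\,dx .
\]
Cauchy's theorem for $k_w-1$ gives
\begin{equation}\label{eq:pleijel}
L\,|f_y(w)-1|\le4\delta L+\sum_{x\in\partial I}\int_0^{y_0}|\Im k_w(x+iv)|\,dv .
\end{equation}
For real $u$,
\[
\int_0^{y_0}\Big|\frac u{u^2+v^2}-\frac u{u^2+y_0^2}\Big|\,dv
\le\frac\pi2\,\frac{y_0^2}{u^2+y_0^2}.
\]
Insert this into the Herglotz representation of $ik_w$. It shows that each integral
in \eqref{eq:pleijel} is at most
\[
y_0\,|\Im k_w(x+iy_0)|+\tfrac\pi2\,y_0\Re k_w(x+iy_0)\le8y_0 .
\]
Thus $|f_y-1|\le148\,\delta$.

As a function of $w$, $\Re k_w(z)$ is the Poisson kernel of the unit disc at the
point $W(z)$. Therefore, as $y\downarrow0$, the measures with density $f_y$ with
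respect to the uniform law on the circle converge weakly to the law of $W(x+i0)$. The
bound on the densities passes to the limit. It remains to observe that
$v\mapsto(v-\Gamma)/(v-\overline\Gamma)$ maps $\Cau_\Gamma$ to the uniform law on the
circle.
\end{proof}

\end{document}
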